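# Global regularity and inviscid damping for the 3-D semigeostrophic equations near affine shear flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every nonzero linear zonal shear flow with a strictly convex geopotential is shown to be asymptotically stable for the 3-D incompressible semigeostrophic equations. This family contains the horizontal Couette flows and the vertically unbounded Eady flows with Richardson number above one. A zonally periodic perturbation that is small in a Gevrey class below 2 generates a unique global smooth solution. No front forms, the flow converges to a nearby zonal steady state, and the dual density scatters along a modified shear.

## 1. Introduction

The 3-D incompressible semigeostrophic equations, with Coriolis parameter one, are
$$(\partial_t+\mathbf v\cdot\nabla)\nabla P=\mathbb J(\nabla P-\mathbf x),\qquad \operatorname{div}\mathbf v=0,\qquad P(t,\cdot)\ \text{convex}. \tag{1.1}$$
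Here $\mathbf v$ is the velocity, $P$ is the geopotential, and $\mathbb J(a_1,a_2,a_3)=(-a_2,a_1,0)$. The field $\mathbf v_g=\mathbb J(\nabla P-\mathbf x)$ is the geostrophic wind. The system models large-scale atmospheric flow and frontogenesis [HB, Ho], and convexity is the stability principle of Cullen and Purser [CP]. In terms of the Legendre transform $P^*(t,\mathbf X)$, it takes the dual form
$$\partial_t\rho+\mathbb J(\mathbf X-\nabla P^*)\cdot\nabla\rho=0,\qquad \det D^2P^*=\rho. \tag{1.2}$$

Global weak solutions were constructed by Benamou and Brenier [BB] for (1.2), and by Ambrosio, Colombo, De Philippis and Figalli [ACDF] for (1.1). See [Fi] for a survey and [CGLWZ] for recent Hölder estimates in three dimensions. Loeper [Lo] proved local existence and uniqueness of smooth periodic solutions; see also [Si]. In two dimensions there are explicit global solutions [MO], and the Euler limit is studied in [Lo, Ar]. The preprint [Ch] announces long-time existence on the 2-D torus. In three dimensions, global regularity has remained open even for small perturbations of a steady state.

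We treat this problem near the steady states
$$\mathbf v_0=(U_0,0,0),\quad U_0(\mathbf x)=\alpha x_2+\beta x_3,\quad P_0=\tfrac12\mathbf x\cdot H\mathbf x,\quad H=\begin{pmatrix}1&0&0\\0&1-\alpha&-\beta\\0&-\beta&N^2\end{pmatrix},$$
under the sole assumption
$$(\alpha,\beta)\neq(0,0),\qquad H>0. \tag{1.3}$$
Lisai and Wilkinson [LW] studied the linearization at quadratic geopotentials and its plane-wave solutions.

Fix a zonal wavenumber $\kappa>0$ and a linear form $U_1(x_2,x_3)$ independent of $U_0$. Define the matrix $G$ by $G\mathbf x=(\kappa x_1,\kappa U_0,U_1)$, and set
$$X=(x,y,w)=GH^{-1}\mathbf X,\qquad P^*=\tfrac12\mathbf X\cdot H^{-1}\mathbf X+\psi(t,X),\qquad \rho=\frac{1+q(t,X)}{\det H}.$$
Let $B=GH^{-1}G^\top>0$ and $n=-\kappa GH^{-1}e_2=(0,n_2,n_3)$. The physical position $\mathbf x=\nabla P^*$ is then given by
$$G\mathbf x=X+B\nabla\psi . \tag{1.4}$$
Since $\mathbb J=e_2\otimes e_1-e_1\otimes e_2$, the system (1.2) becomes
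$$\begin{cases}\partial_tq+W\cdot\nabla q=0,\qquad W=(y-n\cdot\nabla\psi)\,e_1+\partial_x\psi\;n,\\ \det(I+BD^2\psi)=1+q.\end{cases} \tag{1.5}$$
We pose it on $\mathbb D=\mathbb T\times\mathbb R\times\mathbb K$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\mathbb K$ is either $\mathbb T$ or $\mathbb R$. The system is autonomous, and it is convenient to prescribe the data at $t=1$.

For the 2-D Euler equations, nonlinear inviscid damping near Couette flow is due to Bedrossian and Masmoudi [BM]. It was extended to the channel in [IJ1, HIZ] and to monotone shear flows in [IJ2, MZ]. Chen, Wei, Zhang and Zhang [CWZZ] used it to obtain global solutions of the 2-D inhomogeneous Euler equations. In all these works the stream function depends linearly on the vorticity.

Write $\|a\|_{\mathcal G^{\lambda,s}}=\|e^{\lambda\langle\xi\rangle^s}\hat a\|_{L^2}$ and $\|a\|_{\dot H^{-1}}=\||\xi|^{-1}\hat a\|_{L^2}$. Let $\bar a$ be the average of $a$ in the first variable, and let $a_{\neq}=a-\bar a$.

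**Theorem 1.1.** *Assume (1.3), and let $\frac12<s<s_0\le1$, $\lambda_0>0$ and $\sigma>0$. There are $\bar\epsilon,C>0$ such that, if*
$$\|q_{\rm in}\|_{\mathcal G^{\lambda_0,s_0}}+\|q_{\rm in}\|_{\dot H^{-1}}\le\epsilon\le\bar\epsilon,$$
*then (1.5) has a smooth solution on $[1,\infty)\times\mathbb D$ with $q(1)=q_{\rm in}$. The pair $(q,\nabla\psi)$ is unique among solutions with $\nabla\psi\in C_tH^3$ and $B^{-1}+D^2\psi>0$. The following hold for all $t\ge1$.*

1. *There are functions $g(t,v,w)$, $g_\infty(v,w)$ and $f_\infty(z,v,w)$, of norm at most $C\epsilon$ in $\mathcal G^{1,s}$, such that*
$$\|q(t,z+tv,v+g(t,v,w),w)-f_\infty\|_{\mathcal G^{1,s}}+\|g(t)-g_\infty\|_{\mathcal G^{1,s}}\le C\epsilon\, t^{-1+\sigma}.$$

2. *The non-zonal part of the flow is damped:*
$$\|\nabla\psi_{\neq}\|_{L^2\cap L^\infty}\le C\epsilon\,t^{-1},\qquad \|\partial_x\psi\|_{L^2\cap L^\infty}\le C\epsilon\,t^{-2}.$$

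3. *The solution defines a global smooth solution $(P,\mathbf v)$ of (1.1). There is a steady geopotential $P_\infty=\frac12x_1^2+\tilde P_\infty(x_2,x_3)$ such that*
$$\|D^2P-H\|_{L^\infty}+t^{1-\sigma}\|\nabla P-\nabla P_\infty\|_{L^\infty}+t^{2-\sigma}\|\mathbf v-\mathbf v_g\|_{L^\infty}\le C\epsilon .$$

4. *The dual density develops small scales:*
$$\|\nabla q(t)\|_{L^2}\ge C^{-1}t\big(\|\partial_xq_{\rm in}\|_{L^2}-C\epsilon^2\big)-C\epsilon .$$

Some comments are in order.

1. We know of no earlier result giving global smooth solutions of the 3-D system for an open set of data. The hypothesis holds whenever $\nabla\psi(1)$ is small in $\mathcal G^{2\lambda_0,s_0}$, because $\det(I+BD^2\psi)-1$ is a divergence.

2. For $\alpha=0$ the background is the Eady flow, and (1.3) says that $N^2/\beta^2>1$. The domain is then vertically unbounded. This matters, since between rigid lids the Eady flow is linearly unstable [Ea].

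3. For $\beta=0$, take $U_1=\pi x_3/D$ and $\mathbb K=\mathbb T$. By uniqueness, data that are even in $w$ give global solutions between rigid isentropic lids at $x_3=0$ and $x_3=D$. Data independent of $w$ give the corresponding theorem for the 2-D equations.

4. The theorem does not cover large data, the state of rest, or the endpoint $s_0=\frac12$. We do not claim that the loss $t^\sigma$ is necessary.

The main difficulty is that $\partial_y^2\psi_{\neq}$ does not decay. The linearized Monge–Ampère operator therefore has coefficients that keep their size while oscillating at frequency $t$, and these couple resonant and non-resonant modes. In addition, the mean flow depends on two variables. Section 2.1 explains how we handle both points.

**Notation.** Frequencies are $\xi=(k,\eta,m)$ with $k\in\mathbb Z$. Integrals in $\xi$ include sums over the discrete components, and Fourier normalization constants are omitted. We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, $\dot a=\partial_ta$, and
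$$\nabla_t=(\partial_z,\partial_v-t\partial_z,\partial_w),\qquad \xi^t=(k,\eta-kt,m).$$
Decreasing $\sigma$ if necessary, we assume $\sigma\le\min(s-\frac12,\frac1{100})$. Implicit constants depend only on $B,n,s,s_0,\lambda_0,\sigma$.

## 2. Main equations and bootstrap proposition

### 2.1. Main equations and outline of the argument

As in [BM, IJ1], we use coordinates $Z=(z,v,w)$ that follow the mean flow:
$$x=z+tv,\qquad y=v+g(t,v,w),\qquad J=1+\partial_vg,\qquad g(1)=0 .$$
The chain rule reads $\nabla_t=\nabla_X+(\nabla g)\,\partial_y$. Our unknowns are $g$ and
$$F=Jf,\qquad f(t,Z)=q(t,X),\qquad u(t,Z)=(\nabla\psi)(t,X).$$

Put $\tilde u=Bu+ge_2$. The Jacobian of $X+B\nabla\psi$ with respect to $(x,v,w)$ is $\det(I+\nabla_t\tilde u)=J(1+f)$. Also, $u+u^2\nabla g$ is the $\nabla_t$-gradient of $\psi$, where $u=(u^1,u^2,u^3)$. Hence
$$\nabla_t\cdot(Bu)=F-\Sigma_2(\nabla_t\tilde u)-\det\nabla_t\tilde u,\qquad \nabla_t\times u=\nabla_tg\times\nabla_tu^2, \tag{2.1}$$
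where $\Sigma_2$ is the sum of the principal $2\times2$ minors. For $u\in L^2$, the curl equation gives $\bar u^1=0$ and
$$\nabla_t\phi=u_{\neq}+u^2_{\neq}\nabla g,\qquad \phi:=\partial_z^{-1}u^1,\quad \bar\phi=0. \tag{2.2}$$

Let $c=(n_2-n_3\partial_wg)/J$ and $b=n\cdot\bar u-g$. By (2.2),
$$n\cdot u_{\neq}=c(\partial_v-t\partial_z)\phi+n_3\partial_w\phi.$$
A trajectory of $W$ therefore satisfies
$$\frac{dw}{dt}=n_3\partial_z\phi,\qquad \frac{dv}{dt}=c\,\partial_z\phi-\frac{\dot g}J,\qquad \frac{dz}{dt}=\frac{t\dot g}J-b-c\,\partial_v\phi-n_3\partial_w\phi .$$
Let $S=S(t)$ be the Fourier projection onto $\{\langle\xi\rangle\le t^{3/4}\}$. We define $g$ by the second equation below. Since $q\,dX=F\,dZ$, we obtain
$$\dot F+\operatorname{div}(VF)=0,\qquad t\dot g=S(Jb), \tag{2.3}$$
where $\operatorname{div}$ is the ordinary divergence in $Z$ and
$$\begin{gathered}V=\big(\gamma_1-c\,\partial_v\phi-n_3\partial_w\phi,\ \ \gamma_2+c\,\partial_z\phi,\ \ n_3\partial_z\phi\big),\\ \gamma_1=-J^{-1}(1-S)(Jb),\qquad \gamma_2=-t^{-1}J^{-1}S(Jb).\end{gathered} \tag{2.4}$$
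These computations are reversible as long as $\nabla g$ is small.

Several ingredients come from earlier work. Time-dependent Gevrey weights that distinguish resonant modes were introduced in [BM], and we use the form of the bootstrap in [IJ1]. As with the pressure in [CWZZ], we estimate an elliptic problem with oscillating coefficients in both the energy norm and the dissipation norm, using its divergence structure.

Two further choices make the argument close.

**The first** is the pair of unknowns $(F,u)$. Every nonlinear term in (2.1), including those created by the coordinates, is a Jacobian determinant. Its symbol contains a factor $|\xi^t|$ of the output frequency, which offsets the extra weight on resonant modes.

**The second** is the projection $S$. The coordinates follow only the low frequencies of the mean flow, so a derivative of $g$ costs at most $t^{3/4}$, and $g$ needs no resonant weight. The remainder $\gamma_1$ is absorbed by the decrease of the Gevrey radius.

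### 2.2. Energy functional and bootstrap proposition

Define
$$p=|\xi^t|,\qquad h=\frac{t\langle\xi\rangle}{t+\langle\xi\rangle},\qquad \Lambda=p+h,\qquad M=\frac\Lambda p .$$
Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Let $d(t,\eta)=\min_{l\in\mathbb Z\setminus\{0\}}|\eta-lt|$ and
$$r_0=\frac{|\eta|}{t(1+d)},\qquad r=\chi\Big(\frac{\langle\xi\rangle}{t^2}\Big)r_0,\qquad \nu=\frac{\langle\xi\rangle^s}{t^{1+\sigma}},\qquad \mu=\nu+r .$$
By Lemma A.1 we can fix $K\ge1$ with $|\dot M|\le(K-1)\mu M$. Set
$$\Theta(t,\xi)=\int_1^tr(\tau,\xi)\,d\tau,\qquad \lambda(t)=2+\frac K\sigma t^{-\sigma},\qquad A=e^{\lambda(t)\langle\xi\rangle^s-K\Theta}.$$
Then $\dot A=-K\mu A$. For a weight $\omega(t,\xi)$, write
$$\|a\|_\omega=\|A\omega\hat a\|_{L^2},\qquad \|a\|=\|A\hat a\|_{L^2},\qquad \|a\|_\flat=\|a\|_{\langle\xi\rangle^{-4}}.$$
Lemma A.3 gives $\|a\|_{\mathcal G^{1,s}}\lesssim\|a\|_\flat$. The energy and the dissipation are
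$$\mathcal E=\|F\|_M^2+\|g\|_{\langle\xi\rangle}^2,\qquad \mathcal B(t)=\int_1^t\Big(\|F\|^2_{\sqrt\mu M}+\|g\|^2_{\sqrt\mu\langle\xi\rangle}\Big)d\tau .$$

We construct the solution from a *truncated system*. Let $\mathsf P_R$ be the projection onto $\{|\xi|\le R\}$, and replace the first equation of (2.3) by
$$\dot F=-\mathsf P_R\operatorname{div}(VF),\qquad F(1)=\mathsf P_R\big[q_{\rm in}(z+v,v,w)\big].$$
The field $u$ is the small solution of (2.1) given by Proposition 3.1.

**Proposition 2.1.** *Let $(F,g)$ solve the truncated system on $[1,T]$ with $\mathcal E+\mathcal B\le\epsilon_1^2$, where $\epsilon_1$ is sufficiently small. Then on $[1,T]$,*
$$\mathcal E+\mathcal B\le C_0\big(\mathcal E(1)+\epsilon_1^3\big), \tag{2.5}$$
$$\|u\|_\Lambda+t^2\|\phi\|_\flat+t^{2-\sigma}\big(\|V\|_\flat+\|\dot u\|_\flat+\|\dot g\|_\flat\big)\lesssim\epsilon_1 . \tag{2.6}$$
*All constants are independent of $R$ and $T$.*

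This follows from Propositions 3.1, 4.1, 5.1 and 6.1 and Lemma 3.2. In proving them we use
$$\mathcal D(t)=\|F\|_{\sqrt\mu M}+\|g\|_{\sqrt\mu\langle\xi\rangle}+\frac{\epsilon_1}t,\qquad \epsilon_*=\sup_{[1,T]}\|F\|_M+\epsilon_1^2 .$$
The bootstrap assumption gives $\int_1^T\mathcal D^2\,dt\lesssim\epsilon_1^2$ and $\epsilon_*\le2\epsilon_1$. Equation (2.3) gives $Sg=g$.

### 2.3. Proof of Theorem 1.1

**Step 1. Existence.** On a bounded time interval, the truncated system is an ODE for $(F,g)\in\dot H^{-1}\times L^2$ with bounded frequency support. By Proposition 3.1, its right side is Lipschitz in $(F,g)$ near the bootstrap region. It is continuous in $t$ because $S(t)$ is strongly continuous on $L^2$.

Since $s<s_0$ and $M(1,\xi)\le1+1/p$, we have $\mathcal E(1)\lesssim\epsilon^2$. Take $\epsilon_1=C_1\epsilon$ with $C_1$ large, and then take $\bar\epsilon$ small. By (2.5) and continuity, the truncated solutions are global and satisfy $\mathcal E+\mathcal B\le\epsilon_1^2$ and (2.6).

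Thus $(F,g,u)$ and its time derivative are bounded in every Sobolev space, uniformly in $R$. Along a sequence $R\to\infty$, the functions $F,g,u$ converge locally uniformly with all spatial derivatives. At each time their products also converge weakly in every Sobolev space. The operators $S(t)$, $\partial_z^{-1}$ and the zonal average preserve this weak convergence, which in turn implies local uniform convergence. We can therefore pass to the limit in (2.1) and in the integrated form of (2.3). The bounds persist by lower semicontinuity.

As a function of $X$, the limit $u$ is curl free and in $L^2(\mathbb D)$. Its periods vanish, so $u=\nabla\psi$, and $(q,\psi)$ solves (1.5). Moreover $|D^2\psi|\lesssim|\nabla_tu|\lesssim\epsilon$, so the Monge–Ampère equation is uniformly elliptic. Differentiating (1.5) in the frame $(x-ty,y,w)$ gives smoothness in time.

**Step 2. Asymptotics.** We have $\|f\|\lesssim\epsilon$ and $\dot f=-V\cdot\nabla f$. By (2.6) and (B.2),
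$$\|\dot f\|_{\mathcal G^{1,s}}\lesssim\epsilon^2t^{-2+\sigma},\qquad \|\dot g\|_{\mathcal G^{1,s}}+\|\dot u\|_{\mathcal G^{1,s}}\lesssim\epsilon\,t^{-2+\sigma}.$$
Integration proves assertion 1. It also gives $\|\partial_zf(t)\|_{L^2}\ge\|\partial_xq_{\rm in}\|_{L^2}-C\epsilon^2$. Since $J\partial_yq=(\partial_v-t\partial_z)f$, assertion 4 follows.

Averaging in $x$ at fixed $(y,w)$ is the same as averaging in $z$ at fixed $(v,w)$. Assertion 2 therefore follows from (2.6), because $\partial_x\psi=\partial_z\phi$ and $\Lambda\gtrsim t$ for $k\ne0$.

The limit of $u$ is independent of $z$. Hence there is a smooth $\psi_\infty(y,w)$ with $\|\nabla\psi-\nabla\psi_\infty\|_{L^\infty}\lesssim\epsilon t^{-1+\sigma}$. Every function of $(y,w)$ gives a steady solution of (1.5).

**Step 3. Physical variables.** The maps (1.4) are uniformly bi-Lipschitz diffeomorphisms of $\mathbb R^3$. Thus $P$ is smooth and convex, with $D^2P=H+O(\epsilon)$. The inverse maps converge at the same rate as the maps themselves, which gives the bound on $\nabla P-\nabla P_\infty$.

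At the point $\mathbf x$ given by (1.4), define
$$G\mathbf v=W+B(\partial_t+W\cdot\nabla)\nabla\psi .$$
The trajectories of $\mathbf v$ are the images of those of $W$, so the first equation of (1.1) holds. The flow of $W$ preserves both volume and the Jacobian $1+q$ of $X\mapsto X+B\nabla\psi$. Hence $\operatorname{div}\mathbf v=0$. Finally, $\mathbf v_g=HG^{-1}W$ and $(I-H)G^{-1}e_1=0$, so
$$\mathbf v-\mathbf v_g=\partial_z\phi\,(I-H)G^{-1}n+G^{-1}B(\dot u+V\cdot\nabla u)=O(\epsilon t^{-2+\sigma}).$$

**Step 4. Uniqueness.** We use an $\dot H^{-1}$ estimate in the spirit of [Lo]. For two solutions in the stated class, $q_1-q_2=\operatorname{div}(\mathcal C\nabla(\psi_1-\psi_2))$, where
$$\mathcal C=\det B\int_0^1\operatorname{cof}\big(B^{-1}+\theta D^2\psi_1+(1-\theta)D^2\psi_2\big)\,d\theta .$$
The Hessians are continuous and vanish at infinity, so $\mathcal C$ is uniformly positive on compact time intervals. With $\varphi=\Delta^{-1}(q_1-q_2)$, this gives $\|W_1-W_2\|_{L^2}\lesssim\|\nabla\varphi\|_{L^2}$.

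Test the difference of the transport equations with $\varphi$ and integrate by parts. The term $y\partial_x$ is treated on the Fourier side, where it is the transport $-k\partial_\eta$. We obtain
$$\frac d{dt}\|\nabla\varphi\|_{L^2}^2\lesssim\big(\|\nabla W_1\|_{L^\infty}+\|q_2\|_{L^\infty}\big)\|\nabla\varphi\|_{L^2}^2 ,$$
and Gronwall's inequality gives uniqueness. ∎

## 3. Control of the stream function

**Proposition 3.1.** *Fix $t\ge1$, and let $\|F\|_M+\|g\|_{\langle\xi\rangle}\le2\epsilon_1$ with $g$ independent of $z$. Then (2.1) has a unique solution with $\|u\|_\Lambda$ small. It is Lipschitz in $(F,g)$, and*
$$\|u\|_{\omega\Lambda}\lesssim\|F\|_{\omega M}+\epsilon_1\|g\|_{\omega\langle\xi\rangle},\qquad \omega\in\{1,\sqrt\mu\}. \tag{3.1}$$
*For $F,g$ with frequencies in a fixed bounded set, $u$ is a $C^1$ function of $(t,F,g)$.*

*Proof.* If $\nabla_t\cdot E=0$, the system $\nabla_t\cdot(Bu)=a$, $\nabla_t\times u=E$ is equivalent to
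$$\hat u=\frac{\hat a\,\xi^t-(B\xi^t)\times\hat E}{i\,\xi^t\cdot B\xi^t}.$$
The field $\nabla_tg\times\nabla_tu^2$ is $\nabla_t$-divergence free for every $u$. With $Y=(u,g)$, the system (2.1) is therefore equivalent to
$$u=\mathcal LF+\mathcal Q_2(Y,Y)+\mathcal Q_3(Y,Y,Y). \tag{3.2}$$

The symbol of $\mathcal L$ is smooth and homogeneous of degree $-1$ in $\xi^t$. The entries of the symbol $Q_l$ of $\mathcal Q_l$ are sums of terms $\ell(\xi^t)N_l$. Here $\xi=\xi_1+\dots+\xi_l$, and $\ell$ is again smooth and homogeneous of degree $-1$. The factor $N_2$ is a component of $\xi_1^t\times\xi_2^t$, and $N_3=\det(\xi_1^t,\xi_2^t,\xi_3^t)$.

Replacing any one $\xi_i^t$ by $\xi^t$ does not change $N_l$. Writing $p_j=|\xi_j^t|$, we get for every $i$
$$|Q_l|\lesssim\min\Big(1,\frac{p_i}p\Big)\prod_{j\ne i}p_j . \tag{3.3}$$
Consequently
$$\Lambda(\xi)|Q_l|\lesssim\big(p_i+h(\xi)\big)\prod_{j\ne i}p_j\lesssim\langle\xi-\xi_i\rangle\,\Lambda(\xi_i)\prod_{j\ne i}p_j .$$
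Take $\xi_i$ to be the largest frequency. Lemmas A.2 and B.1 give
$$\|\mathcal Q_l(Y_1,\dots,Y_l)\|_{\omega\Lambda}\lesssim\sum_i\|Y_i\|_{\omega\Lambda}\prod_{j\ne i}\|Y_j\|_\Lambda .$$
We also have $\|\mathcal LF\|_{\omega\Lambda}\lesssim\|F\|_{\omega M}$, and $\Lambda\approx\langle\xi\rangle$ for $k=0$.

Thus the right side of (3.2) is a contraction on a ball $\|u\|_\Lambda\le C\epsilon_1$. Its Picard iterates, starting from zero, satisfy
$$\|u_{j+1}\|_{\omega\Lambda}\le C\|F\|_{\omega M}+C\epsilon_1\big(\|u_j\|_{\omega\Lambda}+\|g\|_{\omega\langle\xi\rangle}\big).$$
This proves (3.1).

Finally, $|\partial_t\xi^t|=|k|\le p$, so the time derivatives of the symbols obey the same bounds as the symbols. Freeze the norms at a time $t_0$. The implicit function theorem applied to (3.2) then gives the $C^1$ dependence near $t_0$. ∎

From now on we work under the assumptions of Proposition 2.1. By (3.1) and (A.2),
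$$\|u\|_\Lambda+t\|u_{\neq}\|\lesssim\epsilon_*,\qquad \|u\|_{\sqrt\mu\Lambda}\lesssim\mathcal D . \tag{3.4}$$

**Lemma 3.2.** *We have*
$$\|\phi\|_{\sqrt\mu\,p(p+t)}\lesssim\mathcal D,\qquad \|\phi\|_{\langle\xi\rangle^{-1}}\lesssim\epsilon_1t^{-2}.$$

*Proof.* Apply (B.2) to (2.2) with the weight $\omega(p+t)$, where $\omega\in\{1,\sqrt\mu\}$. On the support of $\hat g$ we have $p+t\le2t$. Hence
$$\|\phi\|_{\omega p(p+t)}\lesssim\|u\|_{\omega\Lambda}+t\|u_{\neq}\|_\flat\|g\|_{\omega\langle\xi\rangle}.$$
Now use (3.4). For the second bound, also use $p(p+t)\gtrsim t^2/\langle\xi\rangle$ for $k\ne0$, which follows from (A.2). ∎

## 4. Control of the mean flow

Expand $J^{-1}$ in powers of $\partial_vg$, and use (B.2) and $Sg=g$. This gives
$$\|a\|\lesssim\epsilon_1,\qquad \|a\|_{\sqrt\mu\langle\xi\rangle}\lesssim t^{3/4}\mathcal D\qquad\text{for }a\in\{\partial_vg,\ J^{-1}-1,\ c-n_2\}. \tag{4.1}$$

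### 4.1. Decay estimates

**Proposition 4.1.** *We have*
$$\|b\|_\flat\lesssim\epsilon_*t^{-1+\sigma},\qquad \|V\|_\flat+\|\dot u\|_\flat+\|\dot g\|_\flat\lesssim\epsilon_1t^{-2+\sigma}.$$

*Proof.* **Step 1. The velocity.** Since $\|Jb\|\lesssim\epsilon_1$,
$$\|(1-S)(Jb)\|_{\langle\xi\rangle^{-j}}\lesssim\epsilon_1t^{-3j/4},\qquad j=2,4. \tag{4.2}$$
Together with Lemma 3.2 and (4.1), this yields
$$\|V\|_\flat+\|\dot g\|_\flat\lesssim t^{-1}\|b\|_\flat+\epsilon_1t^{-2},\qquad \|V\|_{\langle\xi\rangle^{-2}}\lesssim\epsilon_1t^{-1}. \tag{4.3}$$

**Step 2. The time derivative of $u$.** We claim that
$$\|\dot u\|_\flat\lesssim\epsilon_1t^{-1}\|b\|_\flat+\epsilon_*t^{-2}. \tag{4.4}$$
Differentiating (3.2) produces four kinds of terms.

(i) *The derivative falls on $F$.* We have $|\widehat{\mathcal L\dot F}|\lesssim(|\xi|/p)|\widehat{VF}|$. The ratio $|\xi|/p$ equals $1$ for $k=0$, and by (A.2) it is at most $2\langle\xi\rangle^2/t$ for $k\neq0$. Hence
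$$\|\mathcal L\dot F\|_\flat\lesssim\epsilon_1\|V\|_\flat+\epsilon_1t^{-1}\|V\|_{\langle\xi\rangle^{-2}}.$$
By (4.3), this is bounded by the right side of (4.4).

(ii) *The derivative falls on $\mathcal L$.* The resulting symbol is $O(|k|p^{-2})=O(\langle\xi\rangle^3t^{-2})$. This term is $O(\epsilon_*t^{-2})$.

(iii) *The derivative falls on $Q_l$.* The determinant $N_3$ does not depend on $t$, and
$$\xi_1^t\times\xi_2^t=\xi_1\times\xi_2-t\,e_2\times(k_1\xi-k\xi_1).$$
If $k\ne0$, then (A.2) gives $|\dot Q_l|\lesssim t^{-1}\langle\xi\rangle^3\prod_j\langle\xi_j\rangle$, and at least one input is $u_{\neq}$. If $k=0$, then $\dot Q_3=0$ and $|\dot Q_2|\lesssim|k_1|$, so both inputs are $u_{\neq}$. In either case, (3.4) and Lemma B.1 give the bound $C\epsilon_1^2t^{-2}$.

(iv) *The derivative falls on an input $Y$.* Use (3.3), with $i$ the index of that input, and Lemma B.1. The result is at most $C\epsilon_1(\|\dot u\|_\flat+\|\dot g\|_\flat)$. The first part is absorbed, and the second is controlled by (4.3).

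This proves (4.4).

**Step 3. The equation for $b$.** From (2.3) and $Sg=g$,
$$\partial_t(tb)=t\,n\cdot\partial_t\bar u+(1-S)(n\cdot\bar u)-S(b\,\partial_vg).$$
The weight $A$ decreases in time, so (3.4) and (4.4) give
$$\frac d{dt}\|tb\|_\flat\le\frac{C\epsilon_1}t\|tb\|_\flat+\frac{C\epsilon_*}t,\qquad \|b(1)\|_\flat\lesssim\epsilon_* .$$
If $C\epsilon_1\le\sigma/2$, Gronwall's inequality gives $\|tb\|_\flat\lesssim\epsilon_*t^\sigma$. The remaining bounds follow from (4.3) and (4.4). ∎

### 4.2. Top-order estimates

Let $\mathsf Q$ be the Fourier projection onto $\{\xi:t\mu(t,\xi)<1\}$, and set
$$\omega_1=\mu^{-1/2}+\langle\xi\rangle\mu^{1/2},\qquad \omega_2=\langle\xi\rangle\big(\mu^{-1/2}+t\mu^{1/2}\big).$$

**Lemma 4.2.** *We have*
$$\|b\,\partial_vg\|_{\sqrt\mu\langle\xi\rangle}\lesssim\epsilon_1\mathcal D,\qquad \|\mathsf Q(Jb)\|_{\langle\xi\rangle/\sqrt\mu}\lesssim\epsilon_*, \tag{4.5}$$
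$$\|\gamma_1\|_{\omega_1}+\|\gamma_2\|_{\omega_2}+t^{-2}\|c-n_2\|_{\omega_2}\lesssim\mathcal D . \tag{4.6}$$

*Proof.* By (3.4), $\|b\|_{\sqrt\mu\langle\xi\rangle}\lesssim\mathcal D$. The first bound in (4.5) then follows from (B.2), (4.1) and $t^{3/4}\|b\|_\flat\lesssim\epsilon_1$. In particular, $\|Jb\|_{\sqrt\mu\langle\xi\rangle}\lesssim\mathcal D$.

If $t\mu<1$, then $\langle\xi\rangle\le t^{2\sigma}$. Since $\mu\ge t^{-1-\sigma}$,
$$\|\mathsf Q(Jb)\|_{\langle\xi\rangle/\sqrt\mu}\le t^{(1+\sigma)/2+10\sigma}\|Jb\|_\flat\lesssim\epsilon_* .$$

Now put $a_1=(1-S)(Jb)$ and $a_2=t^{-1}S(Jb)$, so that $\gamma_j=-J^{-1}a_j$. On the support of $\hat a_1$, (A.1) gives $\omega_1\le2\sqrt\mu\langle\xi\rangle$. Where $t\mu\ge1$ we have $\omega_2\le2t\sqrt\mu\langle\xi\rangle$, and elsewhere $\omega_2\le2\langle\xi\rangle/\sqrt\mu$. With (4.2), (4.5) and Proposition 4.1, this gives
$$\|a_j\|_{\omega_j}\lesssim\mathcal D,\qquad \|a_j\|_\flat\lesssim\epsilon_1t^{-2+\sigma}.$$
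Both weights satisfy $\omega_j\le2t^{1+\sigma}\sqrt\mu\langle\xi\rangle$ everywhere. By (4.1),
$$\|J^{-1}-1\|_{\omega_j}+\|c-n_2\|_{\omega_j}\lesssim t^{7/4+\sigma}\mathcal D .$$
Since $\frac74+2\sigma<2$, estimate (B.2) proves (4.6). ∎

## 5. Improved control of the dual density

**Proposition 5.1.** *On $[1,T]$,*
$$\|F(t)\|_M^2+\int_1^t\|F\|_{\sqrt\mu M}^2\,d\tau\lesssim\mathcal E(1)+\epsilon_1^3 .$$

*Proof.* Since $\mathsf P_RF=F$, the choice of $K$ gives
$$\frac12\frac d{dt}\|F\|_M^2+\|F\|^2_{\sqrt\mu M}\le-\operatorname{Re}\iint(AM)^2(\xi)\,i\xi\cdot\hat V(\xi-\xi')\,\hat F(\xi')\overline{\hat F(\xi)}\,d\xi\,d\xi' .$$
It suffices to bound the right side by $C\epsilon_1\mathcal D^2$. We split the integral using the symmetric set
$$\Omega=\big\{(\xi,\xi'):\ \min(\langle\xi\rangle,\langle\xi'\rangle)\ge2\max(t^2,\langle\xi-\xi'\rangle)\big\}.$$

**Step 1. The region $\Omega$.** Because $V$ is real, symmetrization replaces $(AM)^2(\xi)\xi$ by
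$$\tfrac12\big[(AM)^2(\xi)\xi-(AM)^2(\xi')\xi'\big].$$
On $\Omega$, (A.1) gives $\langle\xi\rangle^s+t^2\lesssim t^{2-\sigma}\sqrt{\nu(\xi)\nu(\xi')}$. By Lemma B.3, (B.1) and Young's inequality, this region contributes at most
$$Ct^{2-\sigma}\|V\|_\flat\|F\|^2_{\sqrt\mu M}\lesssim\epsilon_1\mathcal D^2 .$$

**Step 2. The complement of $\Omega$.** Let
$$\hat{\mathcal N}(\xi)=\int\mathbf 1_{\Omega^c}\,\xi\cdot\hat V(\xi-\xi')\hat F(\xi')\,d\xi'.$$
By the Cauchy–Schwarz inequality, it suffices to prove
$$\|\mathcal N\|_{M/\sqrt\mu}\lesssim\epsilon_1\mathcal D . \tag{5.1}$$
By (2.4), $\mathcal N$ is a sum of the following multilinear terms, where $\xi_1$ denotes the frequency of $\phi$.

| Inputs | Bound on the symbol |
|---|---|
| $(\phi,F)$ or $(\phi,\,c-n_2,\,F)$ | $C\lvert k_1\xi-k\xi_1\rvert\le2C\lvert\xi\rvert\lvert\xi_1\rvert$ |
| $(\gamma_1,F)$ | $\lvert k\rvert$ |
| $(\gamma_2,F)$ | $\lvert\xi\rvert$ |

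We apply Lemma B.1, distinguishing which input has the largest frequency.

*Case 1: $F$ has the largest frequency.* Outside $\Omega$ we have $\langle\xi\rangle\le3t^2\langle\xi-\xi'\rangle$. By (A.1),
$$\langle\xi\rangle\lesssim\langle\xi-\xi'\rangle\,t^{2-\sigma}\mu(\xi). \tag{5.2}$$
Together with (A.4), this gives $|\xi|M(\xi)\lesssim\langle\xi-\xi'\rangle t^2\mu(\xi)$. The terms containing $\phi$ are therefore bounded by $Ct^2\|\phi\|_\flat\|F\|_{\sqrt\mu}\lesssim\epsilon_1\mathcal D$.

In the terms containing $\gamma_j$ we have $k=k'$. By (A.5) and (5.2), they are bounded by $Ct^{2-\sigma}\|\gamma_j\|_\flat\|F\|_{\sqrt\mu M}$. This is $O(\epsilon_1\mathcal D)$, because $(\gamma_1,\gamma_2,0)=\bar V$.

*Case 2: $\phi$ has the largest frequency.* Lemmas B.2 and 3.2 give the bound
$$C\|\phi\|_{\sqrt\mu\,p(p+t)}\|F\|_\flat\lesssim\epsilon_1\mathcal D.$$

*Case 3: $\gamma_1$ has the largest frequency.* Here $k=k'$, and only $k\ne0$ contributes. By (A.3), $|k|M/\sqrt\mu\lesssim\langle\xi'\rangle\omega_1(\xi)$. By (4.6), the term is bounded by $C\|\gamma_1\|_{\omega_1}\|F\|_\flat\lesssim\epsilon_1\mathcal D$.

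*Case 4: $\gamma_2$ or $c-n_2$ has the largest frequency.* By (A.4), $|\xi|M/\sqrt\mu\lesssim\omega_2$. By (4.6), these terms are bounded by
$$C\big(\|\gamma_2\|_{\omega_2}+\|c-n_2\|_{\omega_2}\|\phi\|_\flat\big)\|F\|_\flat\lesssim\epsilon_1\mathcal D .$$

This proves (5.1). Integration in time completes the proof. ∎

## 6. Improved control of the coordinate function

**Proposition 6.1.** *On $[1,T]$,*
$$\|g(t)\|_{\langle\xi\rangle}^2+\int_1^t\|g\|^2_{\sqrt\mu\langle\xi\rangle}\,d\tau\lesssim\mathcal E(1)+\epsilon_1^3 .$$

*Proof.* By (2.3) and $Sg=g$,
$$\frac12\frac d{dt}\|g\|_{\langle\xi\rangle}^2+K\|g\|_{\sqrt\mu\langle\xi\rangle}^2=\frac1t\operatorname{Re}\int A^2\langle\xi\rangle^2\,\widehat{Jb}\;\overline{\hat g}\,d\xi .$$
Where $t\mu<1$, use the second bound in (4.5). Where $t\mu\ge1$, write $Jb=n\cdot\bar u+b\,\partial_vg-g$ and discard the nonpositive contribution of $-g$. For the other two terms, use $1/t\le\mu$, (3.1) and the first bound in (4.5). The right side is then at most
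$$C\big(\|F\|_{\sqrt\mu M}+\epsilon_1\mathcal D+\epsilon_*t^{-1}\big)\|g\|_{\sqrt\mu\langle\xi\rangle}.$$
Absorb the last factor by Young's inequality and integrate from $g(1)=0$. Proposition 5.1 bounds both $\int_1^T\|F\|^2_{\sqrt\mu M}\,dt$ and $\epsilon_*^2$ by $C(\mathcal E(1)+\epsilon_1^3)$. ∎

## Appendix A. Basic properties of the weights

**Lemma A.1.** *For $t\ge1$ and $\xi\neq0$ the following hold, with constants independent of $K$:*
$$\min(\langle\xi\rangle,t^2)\le t^{2-\sigma}\nu,\qquad\text{and}\qquad \langle\xi\rangle\nu\ge1\ \text{ if }\langle\xi\rangle\ge t^{3/4}; \tag{A.1}$$
$$\Lambda\approx\langle\xi\rangle\ \text{ if }k=0;\qquad \Lambda\approx p+t\ \text{ and }\ t\le2\langle\xi\rangle p\ \text{ if }k\ne0; \tag{A.2}$$
$$\langle\xi\rangle\lesssim\mu\,p(p+t)\quad\text{and}\quad M\lesssim1+\langle\xi\rangle\mu\qquad\text{if }k\ne0; \tag{A.3}$$
$$|\xi|M\lesssim\langle\xi\rangle+th\mu,\qquad |\dot M|\lesssim\mu M; \tag{A.4}$$
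$$|\xi|M(\xi)\lesssim\langle\xi\rangle\langle\xi-\xi'\rangle M(\xi')\qquad\text{if }k=k'. \tag{A.5}$$

*Proof.* Estimate (A.1) follows from $\min(\langle\xi\rangle,t^2)\le\langle\xi\rangle^st^{2-2s}$, together with $2s\ge1+2\sigma$ and $\frac34(1+s)\ge1+\sigma$. Estimate (A.2) follows from $h\approx\min(t,\langle\xi\rangle)$, $|k|t\le p+|\eta|$ and $p\ge|k|$. Note also that $|\xi|\le2tp$.

For the first bound in (A.3), consider three cases.

- If $\langle\xi\rangle\ge t^2$, then $\langle\xi\rangle/p^2\lesssim t^2/\langle\xi\rangle\le1\le\nu$.
- If $\langle\xi\rangle\le t^2$ and $p\ge t/2$, then $\langle\xi\rangle/(pt)\lesssim\langle\xi\rangle/t^2\le\nu$.
- If $\langle\xi\rangle\le t^2$ and $p<t/2$, then $|\eta|\ge t/2$, $\langle\xi\rangle\le3|\eta|$ and $1+d\le2p$. Hence $\langle\xi\rangle/(pt)\lesssim r$.

If $k\ne0$ and $p<t/2$, then $\langle\xi\rangle\ge t/2$ and $h\approx t$. The bound just proved gives $M\approx t/p\lesssim t^2\mu/\langle\xi\rangle$. If $p\ge t/2$, then $M\le3$. If $k=0$, then $|\xi|M=\Lambda$. These three facts give the second bound in (A.3) and the first in (A.4).

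Next, $\dot h=h^2/t^2$ and $|\dot p|\le|k|$, so
$$\frac{|\dot M|}M\le\frac h{t^2}+\frac{h|k|}{p\Lambda}.$$
For $k\neq0$, the inequality $|k|\le(p+|\eta|)/t$ bounds the last term by $Ch/t^2+C\langle\xi\rangle/(p(p+t))$. Now (A.1) and (A.3) give $|\dot M|\lesssim\mu M$.

For $k=0$, (A.5) follows from (A.2). For $k=k'\ne0$, it follows from $M\approx1+t/p$ and $p(\xi')\le p(\xi)+|\xi-\xi'|$. ∎

Call a positive weight $\omega$ *temperate* if $\omega(t,\xi)\le C\langle\xi-\xi'\rangle^C\omega(t,\xi')$ uniformly in $t$. Sums, products and real powers of temperate weights are temperate.

**Lemma A.2.** *The weights $\langle\xi\rangle$, $h$, $p+t$ and $\mu$ are temperate.*

*Proof.* The first two are clear. The third follows from $|p(\xi)-p(\xi')|\le2t|\xi-\xi'|$.

The function $d$ is $1$-Lipschitz in $\eta$, and $1+d\ge t$ for $|\eta|\le1$. Hence
$$r_0+t^{-2}\approx\frac{\langle\eta\rangle}{t(1+d)}+t^{-2}$$
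is temperate. Since $\chi$ is Lipschitz and $r_0\le\langle\xi\rangle/t$,
$$r(\xi)\le\chi\big(\langle\xi'\rangle/t^2\big)\,r_0(\eta)+C|\xi-\xi'|\,t^{-3}\min(\langle\xi\rangle,t^2).$$
By (A.1) and $t^{-2}\le\nu$, the right side is at most $C\langle\xi-\xi'\rangle^C\mu(\xi')$. ∎

**Lemma A.3.** *We have $\Theta=0$ for $\langle\xi\rangle\ge2t^2$. For each $s'\in(\frac12,1)$,*
$$0\le\Theta(t,\xi)\lesssim_{s'}\langle\xi\rangle^{s'},\qquad |\Theta(t,\xi)-\Theta(t,\xi')|\lesssim_{s'}\langle\xi-\xi'\rangle^{s'} .$$

*Proof.* The first statement is immediate. We next show that for $\tau_0>0$,
$$\int_{\tau_0}^\infty r_0(\tau,\eta)\,d\tau\lesssim\frac{|\eta|}{\tau_0}\log(2+|\eta|). \tag{A.6}$$
Let $\eta>0$. For $\tau\ge2\eta$ we have $r_0\le2\eta/\tau^2$. For $\tau_0\le\tau\le2\eta$, the integer $l$ that realizes $d$ satisfies
$$1\le l\le2\eta/\tau_0,\qquad \eta/\tau\le2l,\qquad |\eta-l\tau|\le\eta.$$
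Each such $l$ contributes at most
$$\int_{|\eta-l\tau|\le\eta}\frac{2l\,d\tau}{1+|\eta-l\tau|}=4\log(1+\eta).$$
This proves (A.6). Taking $\tau_0=(\langle\xi\rangle/2)^{1/2}$ gives the bound on $\Theta$.

Regard $\xi$ as a point of $\mathbb R^3$, and let $\mathcal X=\tau\partial_\tau+\eta\partial_\eta$. The function $d$ is locally Lipschitz and homogeneous of degree one in $(\tau,\eta)$. Hence $|\mathcal Xr|\lesssim r_0\mathbf 1_{\langle\xi\rangle\le2\tau^2}$ almost everywhere. Integration by parts gives
$$\eta\,\partial_\eta\Theta=\int_1^t(\mathcal Xr+r)\,d\tau-t\,r(t,\xi)+r(1,\xi).$$
Derivatives in $k$ and $m$ fall only on $\chi$. By (A.6),
$$|\nabla_\xi\Theta|\lesssim\langle\xi\rangle^{s'-1}+\frac{\mathbf 1_{\langle\xi\rangle\le2t^2}}{1+d(t,\eta)}, \tag{A.7}$$
and the last term is needed only for $\partial_\eta\Theta$.

Let $L=|\xi-\xi'|$. If $L\ge\langle\xi\rangle/2$, the bound on $\Theta$ suffices. Otherwise integrate (A.7), first in $\eta$ and then in $(k,m)$. The first term contributes $O(L^{s'})$. The second is present only if $L\lesssim t^2$, and then it contributes
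$$O\big((1+L/t)\log(2+L)\big)=O(\langle L\rangle^{s'}).\qquad∎$$

## Appendix B. Weighted multilinear estimates

Fix $s'\in(\frac12,s)$. Since $(1-s)\lambda\ge2(1-s)>0$, Lemma A.3 and the Cauchy–Schwarz inequality give, for any fixed $C_2$,
$$\big\|\langle\xi\rangle^{C_2}e^{s\lambda\langle\xi\rangle^s+C_2\langle\xi\rangle^{s'}}\hat a\big\|_{L^1}\lesssim\|a\|_\flat . \tag{B.1}$$

**Lemma B.1.** *Let $l\in\{2,3\}$ and*
$$\hat{\mathcal M}(\xi)=\int_{\xi_1+\dots+\xi_l=\xi}\mathfrak m\prod_j\hat a_j(\xi_j).$$
*Suppose that $\mathfrak m$ is supported where $|\xi_i|=\max_j|\xi_j|$, and that*
$$\omega(\xi)|\mathfrak m|\le\omega'(\xi_i)\prod_{j\ne i}\langle\xi_j\rangle^C.$$
*Then $\|\mathcal M\|_\omega\lesssim\|a_i\|_{\omega'}\prod_{j\ne i}\|a_j\|_\flat$. In particular, for temperate $\omega$,*
$$\|a_1a_2\|_\omega\lesssim\|a_1\|_\omega\|a_2\|_\flat+\|a_1\|_\flat\|a_2\|_\omega . \tag{B.2}$$

*Proof.* By concavity, on the support of $\mathfrak m$,
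$$\langle\xi\rangle^s\le\langle\xi_i\rangle^s+s\langle\xi_i\rangle^{s-1}\sum_{j\ne i}|\xi_j|\le\langle\xi_i\rangle^s+s\sum_{j\ne i}\langle\xi_j\rangle^s .$$
With Lemma A.3, this gives
$$A(\xi)\le A(\xi_i)\prod_{j\ne i}e^{s\lambda\langle\xi_j\rangle^s+C\langle\xi_j\rangle^{s'}}.$$
Now apply Young's inequality and (B.1). ∎

**Lemma B.2.** *If $k_1\ne0$ and $p_1=|\xi_1^t|$, then*
$$|k_1\xi-k\xi_1|\,M(\xi)\lesssim\langle\xi-\xi_1\rangle^C\mu(\xi_1)\,p_1(p_1+t).$$

*Proof.* Put $\zeta=\xi-\xi_1$.

Suppose first that $k=k_1$. Then $|k_1\xi-k\xi_1|=|k||\zeta|$. Moreover $|k|M\le|k|+(p+|\eta|)/p\lesssim\langle\xi\rangle$. The claim follows from (A.3) at $\xi_1$.

Suppose now that $k\ne k_1$. Then $|k_1\xi-k\xi_1|\le2|\xi||\zeta|$ and $t\le p+p_1+|\zeta|$. If $p\ge t/2$, then $M\le3$, and (A.3) at $\xi_1$ again suffices. Otherwise $t\lesssim p_1\langle\zeta\rangle$, and (A.4) gives
$$|\xi|M\lesssim\langle\xi\rangle+t^2\mu(\xi)\lesssim\langle\xi\rangle+\langle\zeta\rangle\,p_1t\,\mu(\xi).$$
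Conclude with (A.3) and Lemma A.2. ∎

**Lemma B.3.** *For $(\xi,\xi')\in\Omega$ and $\zeta=\xi-\xi'$,*
$$\frac{|(AM)^2(\xi)\,\xi-(AM)^2(\xi')\,\xi'|}{(AM)(\xi)\,(AM)(\xi')}\lesssim\big(\langle\xi\rangle^s+t^2\big)\langle\zeta\rangle\,e^{s\lambda\langle\zeta\rangle^s}.$$

*Proof.* On $\Omega$ we have $\langle\xi\rangle\approx\langle\xi'\rangle$. At both frequencies $\Theta=0$ and $0\le M-1\le t/p\lesssim t^2/\langle\xi\rangle$. Hence $\delta=\log\big((AM)(\xi)/(AM)(\xi')\big)$ satisfies
$$|\delta|\le s\lambda\min(\langle\xi\rangle,\langle\xi'\rangle)^{s-1}|\zeta|+\frac{Ct^2}{\langle\xi\rangle}\le s\lambda\langle\zeta\rangle^s+C .$$
The left side of the claim equals $|e^\delta\xi-e^{-\delta}\xi'|$, which is at most $(2|\xi||\delta|+|\zeta|)e^{|\delta|}$. Use the first bound on $|\delta|$ in the prefactor and the second in the exponent. ∎
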